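\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\ca}{\curvearrowright}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Ad}{\operatorname{Ad}}

\title[Mixing actions with non-conjugate Cartan subalgebras]{Mixing actions of product groups \\ with non-conjugate Cartan subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a free probability measure preserving action of $\Z\times\mathbb F_2$ which is mixing of all orders and whose $\rm II_1$ factor has two Cartan subalgebras that are not conjugate by any automorphism. This answers a question of Popa, who asked in 2013 whether uniqueness of the Cartan subalgebra can fail for a free mixing action of a non-amenable group. We also show that $\Z\times\La$ has a free mixing action with a stable orbit equivalence relation if and only if $\La$ has the Haagerup property. The actions are obtained by an orbit equivalence built from the Gaussian exponentials of a proper cocycle.
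\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A free, ergodic, probability measure preserving (p.m.p.)\ action $\G\ca X$ gives rise to a $\rm II_1$ factor $M=L^\infty(X)\rtimes\G$ with a distinguished Cartan subalgebra $L^\infty(X)$. By a theorem of Singer \cite{Sing}, the inclusion $L^\infty(X)\subset M$ carries the same information as the orbit equivalence relation of the action. To decide how much of the action is remembered by $M$ alone, one therefore has to know whether $M$ has other Cartan subalgebras.

Deformation/rigidity theory has produced many uniqueness theorems. Ozawa and Popa \cite{OPI,OPII} proved the first ones, for profinite actions of free groups and of lattices in rank one. These were extended to hyperbolic groups and their products in \cite{CS,CSU}, and to arbitrary actions of such groups by Popa and Vaes \cite{PVI,PVII}. Boutonnet, Ioana and Peterson \cite{BIP} reached all weakly amenable, properly proximal groups; see \cite{OTY} for recent examples of properly proximal groups. In a second line of work, mixing properties of the action make up for the lack of negative curvature in the group. This is the case for Popa's strong rigidity theorems \cite{PoI} and for the $W^*$-superrigidity results of \cite{Io,CP,Bo}.

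On the other hand, Connes and Jones \cite{CJ} found a factor with two Cartan subalgebras that are not conjugate by an automorphism, and further examples appear in \cite{OPII,SV,KV}. In the constructions known to us for non-amenable groups, the second Cartan subalgebra comes from group elements which go to infinity while acting more and more trivially, for instance in an abelian normal subgroup acting by translations on a compact group. A mixing action has no such elements. In his list of open problems \cite{PoPr}, Popa asked:

\begin{quote}
\emph{Is there a free, mixing, p.m.p.\ action $\G\ca X$ of a non-amenable group such that $L^\infty(X)\rtimes\G$ does not have a unique Cartan decomposition?}
\end{quote}

To our knowledge the question has remained open. The purpose of this paper is to show that the answer is yes, whether uniqueness is understood up to unitary conjugacy or up to automorphisms.

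Our tool is the one with which Chifan, Sinclair and Udrea \cite{CSU}, following \cite{PeSi,Sin,CS}, prove uniqueness for actions of product groups. A proper cocycle $b$ is exponentiated over a Gaussian space, and three features of the resulting functions $\exp(\sqrt{-1}\,t\,b(\la))$ are exploited. For fixed $\la$ they tend to $1$ as $t\to0$. For fixed $t>0$ they equidistribute as $\la\to\infty$. Finally, the Gaussian action has spectral gap when the coefficients of $b$ are weakly-$\ell^2$ and the group is non-amenable. We use these functions to deform the orbit structure of an action instead of its von Neumann algebra. The first feature makes the deformation converge, the second makes the new action mixing, and the third tells two Cartan subalgebras apart.

\subsection*{Statement of results}
A representation is \emph{weakly-$\ell^2$} if it is weakly contained in the regular representation. Our main result is the following.

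\begin{thm}\label{thmA}
Let $\La$ be a countable non-amenable group which has a subgroup of index two and admits a proper cocycle into a weakly-$\ell^2$ representation. Then $\G=\Z\times\La$ has a free p.m.p.\ action $\G\ca X$ such that:
\begin{enumerate}
\item the action is mixing of all orders;
\item $M=L^\infty(X)\rtimes\G$ contains a Cartan subalgebra whose Feldman--Moore $2$-cocycle is non-trivial. In particular, no automorphism of $M$ carries it onto $L^\infty(X)$.
\end{enumerate}
\end{thm}

\noindent The action of a free group on its Cayley tree provides a proper cocycle into a multiple of the regular representation. Thus one of the simplest non-amenable groups already answers Popa's question.

\begin{cor}\label{corB}
For every $2\le n<\infty$, the group $\Z\times\mathbb F_n$ has a free, mixing, p.m.p.\ action whose crossed product has two Cartan subalgebras that are not conjugate by an automorphism.
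\end{cor}

If one is interested only in unitary conjugacy, the hypotheses on the representation and on the subgroup can be dropped. Recall that an ergodic equivalence relation $\mathcal R$ is \emph{stable} if $\mathcal R\cong\mathcal R\times\mathcal R_0$, where $\mathcal R_0$ is the ergodic hyperfinite $\rm II_1$ relation \cite{JS}.

\begin{thm}\label{thmC}
Let $\La$ be a countably infinite group with the Haagerup property. Then $\Z\times\La$ has a free p.m.p.\ action which is mixing of all orders and whose orbit equivalence relation is stable. The crossed product is a McDuff factor with $2^{\aleph_0}$ Cartan subalgebras, no two of which are unitarily conjugate.
\end{thm}

The group $\Z\times\La$ always has stable actions, namely product actions; see \cite{Ki} for general central extensions. It is also known that the Haagerup property is equivalent to the existence of a mixing action that is not strongly ergodic \cite[Chapter 2]{CCJJV}, by the Gaussian method of Connes and Weiss \cite{CW}. The content of Theorem \ref{thmC} is that a single action can be both stable and mixing. Its hypothesis cannot be weakened.

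\begin{cor}\label{corD}
Let $\La$ be a countably infinite group. Then $\Z\times\La$ has a free, mixing, p.m.p.\ action with a stable orbit equivalence relation if and only if $\La$ has the Haagerup property.
\end{cor}

The proofs begin with an action of $\Sigma\times\La$, where $\Sigma$ is locally finite. This action is far from mixing, and a second Cartan subalgebra is obtained by a Fourier transform, as in \cite{OPII}. We then arrange each $\Sigma$-orbit in a line by concatenating larger and larger finite blocks, as in Dye's theorem \cite{Dye}. At each step the new block is rotated cyclically by a random amount. These rotations play the role of Ornstein's random spacers \cite{Or}. The new difficulty is that the shift along the lines must commute with an action of the non-amenable group $\La$. This is achieved by reading the rotations off the Gaussian exponentials.

\section{Cartan Subalgebras and Orbit Equivalence}

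All groups are countable and all probability spaces are standard. An action $\G\ca(X,\mu)$ is \emph{mixing of all orders} if, for all $f_1,\dots,f_s\in L^\infty(X)$,
\[
\int\prod_{i=1}^s f_i(g_ix)\,d\mu(x)\longrightarrow\prod_{i=1}^s\int f_i\,d\mu
\qquad\text{as } g_{i'}g_i^{-1}\to\infty\text{ for all } i\ne i'.
\]
If two free p.m.p.\ actions on $X$ have the same orbits, then their crossed products are isomorphic by an isomorphism which is the identity on $L^\infty(X)$ \cite{Sing,FM}. Our orbit equivalence will be described by its cocycle.

\begin{lem}\label{cocycle}
Let $G\ca X$ be a free p.m.p.\ action and let $\varphi:G\times X\to\G$ be a Borel cocycle such that $\varphi(\cdot,x):G\to\G$ is bijective for every $x$. Then the formula $\varphi(\g,x)*x=\g x$ defines a free p.m.p.\ action of $\G$ with the same orbits.
\end{lem}

\begin{proof}
The identity $\varphi(\g'\g,x)=\varphi(\g',\g x)\varphi(\g,x)$ says that $*$ is an action. It is free and has the same orbits because $\varphi(\cdot,x)$ is bijective. Each $g\in\G$ acts by a bijection which agrees piecewise with elements of $G$, so it preserves the measure.
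\end{proof}

We need two ways of distinguishing Cartan subalgebras. The first is the easy half of Popa's intertwining criterion \cite{PoI}.

\begin{lem}\label{intertwine}
Let $A,B$ be von Neumann subalgebras of a $\rm II_1$ factor $M$. If there are unitaries $a_n\in A$ with $\|E_B(xa_ny)\|_2\to0$ for all $x,y\in M$, then $A$ and $B$ are not unitarily conjugate.
\end{lem}

\begin{proof}
If $uAu^*=B$, then $\|E_B(ua_nu^*)\|_2=1$ for all $n$.
\end{proof}

By \cite{FM}, every Cartan inclusion has the form $L^\infty(X)\subset L(\mathcal R,\mathfrak s)$ for an equivalence relation $\mathcal R$ and a $2$-cocycle $\mathfrak s$. The class of $\mathfrak s$ is an invariant of the inclusion, and it is trivial when the inclusion comes from a free action.

\begin{lem}\label{lifts}
Let $A\subset M$ be a Cartan subalgebra with trivial $2$-cocycle. Then one can assign to each $u\in\mathcal N_M(A)$ a unitary $f_u\in A$ in such a way that $f_uu$ commutes with $f_vv$ whenever $\Ad u$ and $\Ad v$ commute on $A$.
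\end{lem}

\begin{proof}
Write $M=L(\mathcal R)$. The full group of $\mathcal R$ has a canonical unitary representation $T\mapsto u_T\in\mathcal N_M(A)$, with $u_T$ implementing $T$ on $A$. Every $u\in\mathcal N_M(A)$ implements some $T$ in the full group. Set $f_u=u_Tu^*$, which lies in $A'\cap M=A$.
\end{proof}

\section{The Gaussian Construction, Circle Extensions and Weak Containment}\label{gauss}

Let $\pi:\La\to\mathcal O(\mathcal H)$ be an orthogonal representation on a separable real Hilbert space. The Gaussian construction (see \cite{PeSi}) provides a p.m.p.\ action $\La\ca\Omega_{\mathcal H}$ and a linear map $\xi\mapsto\widehat\xi\in L^2(\Omega_{\mathcal H})$. The functions $\widehat\xi$ are centered Gaussian variables of variance $\|\xi\|^2$, they generate the $\s$-algebra, and $\widehat{\pi_\la\xi}(\omega)=\widehat\xi(\la^{-1}\omega)$. We use three standard facts.

\begin{itemize}
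\item Direct sums of representations correspond to products of Gaussian actions.
\item An equivariant isometry $J:\mathcal H\to\mathcal K$ induces an equivariant, trace preserving embedding $L^\infty(\Omega_{\mathcal H})\to L^\infty(\Omega_{\mathcal K})$, sending $\exp(\sqrt{-1}\,\widehat\xi\,)$ to $\exp(\sqrt{-1}\,\widehat{J\xi})$.
\item The Koopman representation on $L^2(\Omega_{\mathcal H})\ominus\mathbb C$ is the sum of the symmetric tensor powers of the complexification of $\pi$. By Fell's absorption principle, it is weakly-$\ell^2$ if $\pi$ is.
\end{itemize}

From now on $\La$ is infinite and $b:\La\to\mathcal H$ is a proper cocycle. Thus $b(\la\la')=b(\la)+\pi_\la b(\la')$, and $\|b(\la)\|\to\infty$ as $\la\to\infty$. Such a cocycle exists precisely when $\La$ has the Haagerup property \cite{CCJJV}. We add a copy of the regular representation to $\pi$, so that $\La$ acts freely on $\Omega=\Omega_{\mathcal H}$. If $\pi$ was weakly-$\ell^2$, it remains so.

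The function $c(\la,\omega)=\widehat{b(\la^{-1})}(\omega)$ satisfies $c(\la\la',\omega)=c(\la,\la'\omega)+c(\la',\omega)$, and $c(\la,\cdot)$ has variance $\|b(\la)\|^2$. For $t>0$ we therefore obtain a free p.m.p.\ action of $\La$ on
\[
Y_t=\Omega\times\mathbb R/\Z,\qquad \la(\omega,\theta)=(\la\omega,\ \theta+t\,c(\la,\omega)).
\]
This is the circle extension defined by the Gaussian exponential of $b$, a construction which goes back to Parthasarathy and Schmidt \cite{PaSc}.

\begin{prop}\label{circle}
Fix $t>0$ and an integer $L\ge1$. Define $r:Y_t\to\Z/L\Z$ by $r(\omega,\theta)=\lfloor L\theta\rfloor$. Then $r$ is uniformly distributed, and:
\begin{enumerate}
\item the set $\{y: r(\la y)\ne r(y)\}$ has measure at most $Lt\|b(\la)\|$;
\item as $\la\to\infty$, the law of $(r(y),r(\la y))$ converges to the uniform measure on $(\Z/L\Z)^2$.
\end{enumerate}
\end{prop}

\begin{proof}
For fixed $\omega$, the set of $\theta$ with $r(\la y)\ne r(y)$ has measure at most $Lt|c(\la,\omega)|$. Integrating over $\omega$ gives (1).

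The Fourier coefficient at $(m,m')\in\Z^2$ of the law of $(\theta,\theta+tc(\la,\omega))$ vanishes unless $m'=-m$, in which case it is $\exp(-2\pi^2m^2t^2\|b(\la)\|^2)$. Since $b$ is proper, this law converges weakly to Haar measure on $(\mathbb R/\Z)^2$. The squares on which $(r,r)$ is constant have negligible boundary, so (2) follows.
\end{proof}

For small $t$, the action on $Y_t$ has almost invariant functions of mean zero. The next lemma shows that, for weakly-$\ell^2$ coefficients, it nevertheless has no approximate eigenfunctions with a sign character as eigenvalue. The proof uses the rotational symmetry of Gaussian spaces which underlies Popa's malleability.

\begin{lem}\label{gap}
Assume that $\La$ is non-amenable and $\pi$ is weakly-$\ell^2$. Let $\sgn:\La\to\{\pm1\}$ be a non-trivial homomorphism, and let $Y=\prod_{\iota\in I}Y_{t_\iota}$ be a countable product with the diagonal action. Then no multiple of the Koopman representation on $L^2(Y)$ weakly contains $\sgn$.
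\end{lem}

\begin{proof}
Write $Y=\Omega_{\mathcal K}\times(\mathbb R/\Z)^I$, where $\mathcal K=\mathcal H^{\oplus I}$. Fourier expansion in the second variable splits $L^2(Y)$ into invariant copies of $L^2(\Omega_{\mathcal K})$, indexed by the finitely supported $m\in\Z^I$. On the $m$-th copy, composition with $\la$ is the operator
\[
F\mapsto (F\circ\la)\,w_m(\la),\qquad w_m(\la)=\exp\big(2\pi\sqrt{-1}\,\widehat{\beta_m(\la)}\big),
\]
where $\beta_m(\la)=(m_\iota t_\iota\, b(\la^{-1}))_\iota\in\mathcal K$.

Suppose the conclusion fails. If a unit vector in a direct sum of representations is an approximate eigenvector for a finite subset of $\La$, then so is one of its normalized components, with no larger sum of squared errors. Hence there are indices $m_k$ and unit vectors $F_k\in L^2(\Omega_{\mathcal K})$ with
\begin{equation}\label{approx}
\|(F_k\circ\la)\,w_{m_k}(\la)-\sgn(\la)F_k\|_2\to0\quad\text{for all }\la\in\La.
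\end{equation}
In particular, the vectors $|F_k|$ are almost invariant. The representation on $L^2(\Omega_{\mathcal K})\ominus\mathbb C$ is weakly-$\ell^2$ and $\La$ is non-amenable, so $\||F_k|-1\|_2\to0$. Replacing $F_k$ by its phase, we may assume that $|F_k|=1$.

For $s=0,1,2$, consider the equivariant isometries
\[
J_s:\mathcal K\to\mathcal K\oplus\mathcal K,\qquad J_s\xi=\big(\cos(2\pi s/3)\,\xi,\ \sin(2\pi s/3)\,\xi\big),
\]
and the induced embeddings $\alpha_s:L^\infty(\Omega_{\mathcal K})\to L^\infty(\Omega_{\mathcal K\oplus\mathcal K})$. Since $J_0+J_1+J_2=0$, we have $\prod_s\alpha_s(w_m(\la))=1$. Apply the $\alpha_s$ to \eqref{approx} and multiply. As $\sgn^3=\sgn$, the unitaries $H_k=\prod_s\alpha_s(F_k)$ satisfy
\[
\|H_k\circ\la-\sgn(\la)H_k\|_2\to0\quad\text{for all }\la\in\La.
\]
Thus $\sgn\otimes L^2(\Omega_{\mathcal K\oplus\mathcal K})$ has almost invariant vectors. This is impossible, because it is the direct sum of $\sgn$ and a weakly-$\ell^2$ representation.
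\end{proof}

\section{An Orbit Equivalence Associated with Products of Gaussian Actions}\label{oe}

We keep the assumptions on $\La$ and $b$, and fix a homomorphism $\chi:\La\to\Z/2\Z$, which may be trivial.

\subsection{The model action}

\begin{notation}
For $n\ge0$ put
\[
d_n=2^{n+1},\qquad m_n=2d_n,\qquad L_0=1,\qquad L_{n+1}=m_nL_n,\qquad t_n=2^{-n}/L_{n+1}.
\]
Let $E=\bigoplus_{n\ge0}\Z/2\Z$ and $C=\bigoplus_{n\ge0}\Z/d_n\Z$. Let $\bar E$ and $\bar C$ be the corresponding direct products, with Haar measure, and set $\mathbf 1=(1,1,\dots)\in\bar E$.

Set $\Sigma=E\times C$, and let $\Sigma_n$ be the subgroup of elements supported on the coordinates $<n$. It has order $L_n$. For $\s\in\Sigma$, we denote by $\s_{\ge n}$ and $\s_{>n}$ the elements obtained by keeping only the indicated coordinates. Finally, $C_{>n}=\{j\in C: j=j_{>n}\}$.
\end{notation}

Consider the product probability spaces
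\[
Y=\prod_{n\ge0}Y_{t_n}^{\,C_{>n}},\qquad (X,\mu)=\bar E\times\bar C\times Y.
\]
A point of $X$ is written $x=(\e,a,y)$, with $y=(y_{n,i})_{n\ge0,\,i\in C_{>n}}$. The group $G=\Sigma\times\La$ acts on $X$ by
\begin{equation}\label{model}
(e,j,\la)(\e,a,y)=\big(\e+e+\chi(\la)\mathbf 1,\ a+j,\ y'\big),\qquad y'_{n,i}=\la\,y_{n,\,i+j_{>n}}.
\end{equation}
This action preserves $\mu$. The group $C\times\La$ acts freely on $\bar C\times Y$, and $E$ acts freely on $\bar E$, so the action of $G$ is free. We call $\Sigma_nx$ the \emph{$n$-block} of $x$.

\subsection{Ordering the blocks}
Identify $a_n$ with an element of $\{0,\dots,d_n-1\}$, and define
\[
\rho_n(x)=\begin{cases}a_n&\text{if }\e_n=\e_{n+1},\\ m_n-1-a_n&\text{if }\e_n\ne\e_{n+1}.\end{cases}
\]
The function $\rho_n$ is invariant under $\Sigma_n\times\La$. It labels the $m_n$ different $n$-blocks in each $(n+1)$-block bijectively by $\{0,\dots,m_n-1\}$. In particular, it is uniformly distributed.

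Next, let $r_n(x)=\lfloor L_{n+1}\theta\rfloor\in\Z/L_{n+1}\Z$, where $\theta$ is the circle coordinate of $y_{n,0}$. The function $r_n$ is invariant under $\Sigma_{n+1}$. By Proposition \ref{circle},
\begin{equation}\label{slow}
\mu\{x: r_n(\la x)\ne r_n(x)\}\le2^{-n}\|b(\la)\|.
\end{equation}

We now define \emph{positions} $p_n:X\to\{0,\dots,L_n-1\}$ by $p_0=0$ and
\begin{equation}\label{pos}
q_n=p_n+L_n\rho_n,\qquad p_{n+1}\equiv q_n+r_n\pmod{L_{n+1}}.
\end{equation}
In words, the $n$-blocks are placed one after another in the order given by $\rho_n$, and the resulting $(n+1)$-block is rotated by $r_n$. By induction, $p_n$ maps each $n$-block bijectively onto $\{0,\dots,L_n-1\}$. So each level set of $p_n$ is a fundamental domain for $\Sigma_n$, and therefore
\begin{equation}\label{indep}
p_n\text{ is uniformly distributed and independent of the $\Sigma_n$-invariant $\s$-algebra.}
\end{equation}

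Say that $n$ is \emph{good for $x$} if $L_n\le p_{n+1}(x)<L_{n+1}-L_n$. By \eqref{indep}, this fails on a set of measure $2/m_n$.

\begin{lem}\label{step}
If $n$ is good for $x$, and $z\in X$ satisfies $\rho_n(z)=\rho_n(x)$ and $r_n(z)=r_n(x)$, then
\[
p_{n+1}(z)-p_{n+1}(x)=p_n(z)-p_n(x).
\]
\end{lem}

\begin{proof}
Let $\delta=p_n(z)-p_n(x)$, so that $|\delta|<L_n$. By \eqref{pos}, the numbers $p_{n+1}(z)$ and $p_{n+1}(x)+\delta$ are congruent modulo $L_{n+1}$. Both lie in $[0,L_{n+1})$.
\end{proof}

\subsection{The new action}
By \eqref{slow} and the Borel--Cantelli lemma, there is a $G$-invariant conull Borel set on which the action is free and every point $x$ has the following properties: all large $n$ are good for $x$, and for each $\la$ we have $r_n(\la x)=r_n(x)$ for all large $n$. We restrict to this set.

For $\g\in G$ and $n$ large, the functions $\rho_n$ and $r_n$ then agree at $x$ and $\g x$. By Lemma \ref{step}, the sequence $p_n(\g x)-p_n(x)$ is eventually constant. Its limit
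\[
D(\g,x)=\lim_n\big(p_n(\g x)-p_n(x)\big)
\]
is a Borel cocycle $D:G\times X\to\Z$.

\begin{prop}\label{newaction}
The group $\G=\Z\times\La$ has a free p.m.p.\ action $*$ on $X$ with the same orbits as $G$. For $g=(k,\la)$, the point $g*x$ is the unique $z\in\Sigma\la x$ such that $p_n(z)=p_n(x)+k$ for all large $n$.
\end{prop}

\begin{proof}
We claim that $\s\mapsto D(\s,x)$ is a bijection from $\Sigma$ onto $\Z$. If $D(\s,x)=D(\s',x)$, then for large $n$ the points $\s x$ and $\s'x$ have the same position in the same $n$-block. Hence $\s=\s'$.

Given $k\in\Z$, choose $n\ge1$ such that $|k|\le L_{n-1}$ and all $l\ge n-1$ are good for $x$. Then $0\le p_n(x)+k<L_n$, so there is $\s\in\Sigma_n$ with $p_n(\s x)=p_n(x)+k$. For $l\ge n$, both $\rho_l$ and $r_l$ are $\Sigma_n$-invariant. Lemma \ref{step} gives $D(\s,x)=k$, which proves the claim.

Since $D(\s\la,x)=D(\s,\la x)+D(\la,x)$, the cocycle $\varphi(\s\la,x)=(D(\s\la,x),\la)$ satisfies the hypothesis of Lemma \ref{cocycle}.
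\end{proof}

\section{Mixing of All Orders}

For $g=(k,\la)\in\G$ we write
\[
g*x=\s_g(x)\,\la x,\qquad \s_g(x)=(e_g(x),j_g(x))\in E\times C,
\]
and we set
\[
\Xi_n(g)=\{x\in X: j_g(x)_{\ge n}=0\}.
\]
These sets increase with $n$. Outside $\Xi_n(g)$, the $n$-blocks of $x$ and $g*x$ read disjoint families of coordinates of $y$ at the levels below $n$. We will show that $\Xi_n(g)$ is small when $g$ is large, and that the disjointness yields independence.

\begin{notation}
Let $v_n(x)$ be the collection of the coordinates $\e_l$, $a_l$ and $y_{l,i}$ with $l\ge n$ and $i\in C_{>l}$. Let $w_n(x)$ be the collection of the coordinates $\e_l$, $a_l$ and $y_{l,i}$ with $l<n$ and $i\in C_{>l}\cap\Sigma_n$. Let $\mathcal U_n$ be the $\s$-algebra generated by $v_n$ and $p_n$. For $z\in X$ and $0\le p<L_n$, let $z[p]_n$ be the point of $\Sigma_nz$ at which $p_n=p$.
\end{notation}

The following facts are immediate from \eqref{model} and \eqref{pos}.

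\begin{itemize}
\item The map $v_n$ is $\Sigma_n$-invariant, and $v_n(\g x)$ is a function of $v_n(x)$ for every $\g\in G$.
\item For $l\ge n$, the position $p_l$ is a function of $(p_n,v_n)$.
\item The position $p_n$ is a function of $(w_n,\e_n)$, and $w_n(\s x)$ is a function of $w_n(x)$ for $\s\in\Sigma_n$.
\item The $\s$-algebras generated by the $w_n$ increase, and together they generate the $\s$-algebra of $X$.
\end{itemize}

\begin{lem}\label{meas}
For all $g=(k,\la)$ and $n$, the functions $x\mapsto\s_g(x)_{\ge n}$ and $x\mapsto p_n(g*x)$ are $\mathcal U_n$-measurable.
\end{lem}

\begin{proof}
Fix $\tau\in\Sigma$ with $\tau=\tau_{\ge n}$, fix $p$, and let $z=(\tau\la x)[p]_n$. The two functions take the values $\tau$ and $p$ exactly when $g*x=z$. By Proposition \ref{newaction}, this means that $p_l(z)=p_l(x)+k$ for all large $l$. Now $p_n(z)=p$ and $v_n(z)=v_n(\tau\la x)$, so for $l\ge n$ both sides of this equation are $\mathcal U_n$-measurable functions of $x$.
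\end{proof}

\begin{lem}\label{sep}
For every $n$, we have $\mu(\Xi_n(g))\to0$ as $g\to\infty$ in $\G$.
\end{lem}

\begin{proof}
Write $g=(k,\la)$ and $x'=g*x$. If $x\in\Xi_l(g)$, then \eqref{model} shows that $a_l(x')=a_l(x)$ and $y_{l,0}(x')=\la y_{l,0}(x)$. Consequently,
\begin{equation}\label{mirror}
\rho_l(x')\in\{\rho_l(x),\ m_l-1-\rho_l(x)\}\quad\text{and}\quad r_l(x')=r_l(\la x)\qquad\text{on }\Xi_l(g).
\end{equation}
After passing to subsequences, it is enough to treat two cases.

\smallskip\noindent\emph{Case 1: $\la\to\infty$.} Fix $l\ge n$, and define residues $q,q'\in\{0,\dots,L_{l+1}-1\}$ by
\[
q\equiv p_{l+1}(x)-r_l(x),\qquad q'\equiv p_{l+1}(x')-r_l(\la x).
\]
Then $q=q_l(x)$, and on $\Xi_l(g)$ we have $q'=q_l(x')$. By \eqref{mirror}, the set $\Xi_l(g)$ is contained in the event
\begin{equation}\label{event}
\lfloor q'/L_l\rfloor\in\big\{\lfloor q/L_l\rfloor,\ m_l-1-\lfloor q/L_l\rfloor\big\}.
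\end{equation}

The pair $(r_l(x),r_l(\la x))$ is a function of $y_{l,0}$. This coordinate is independent of $v_{l+1}$, and both are $\Sigma_{l+1}$-invariant. By \eqref{indep}, the pair is therefore independent of $\mathcal U_{l+1}$. On the other hand, $p_{l+1}(x)$ and $p_{l+1}(x')$ are $\mathcal U_{l+1}$-measurable by Lemma \ref{meas}. Proposition \ref{circle}(2) now shows that the law of $(q,q')$ tends to the uniform law, uniformly in $k$. Under the uniform law, \eqref{event} has probability $2/m_l$. Hence $\limsup\mu(\Xi_n(g))\le2/m_l$, and $l\ge n$ was arbitrary.

\smallskip\noindent\emph{Case 2: $\la$ is fixed and $|k|\to\infty$.} For $N\ge n$, let $B_N$ be the set of $x$ such that every $l\ge N$ is good for $x$ and satisfies $r_l(\la x)=r_l(x)$. Then $\mu(B_N)\to1$ as $N\to\infty$.

Assume that $|k|\ge L_N$ and $x\in\Xi_n(g)\cap B_N$. By \eqref{mirror}, we have $r_l(x')=r_l(x)$ for all $l\ge N$. If we also had $\rho_l(x')=\rho_l(x)$ for all $l\ge N$, Lemma \ref{step} would give $k=p_N(x')-p_N(x)$, contradicting $|k|\ge L_N$. So there is a largest $l\ge N$ with $\rho_l(x')\ne\rho_l(x)$, and then $\rho_l(x')=m_l-1-\rho_l(x)$.

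Lemma \ref{step}, applied at the levels above $l$, gives $p_{l+1}(x')=p_{l+1}(x)+k$. Thus $q_l(x')\equiv q_l(x)+k$ modulo $L_{l+1}$, and so
\[
-1-\rho_l(x)\equiv\rho_l(x)+\lfloor k/L_l\rfloor+\eta\pmod{m_l}\qquad\text{for some }\eta\in\{0,1\}.
\]
For given $k$ and $l$, at most four values of $\rho_l(x)$ satisfy this condition. Since $\rho_l$ is uniformly distributed,
\[
\limsup_{|k|\to\infty}\mu(\Xi_n(g))\le1-\mu(B_N)+\sum_{l\ge N}\frac4{m_l}.
\]
The right side tends to $0$ as $N\to\infty$.
\end{proof}

\begin{lem}\label{decouple}
Let $n\ge1$, and let $f_1,\dots,f_s$ be functions of $w_{n-1}$ with $\|f_i\|_\infty\le1$. For all $g_1,\dots,g_s\in\G$,
\[
\Big|\int\prod_i f_i(g_i*x)\,d\mu(x)-\prod_i\int f_i\,d\mu\Big|\le2\sum_{i<i'}\mu\big(\Xi_n(g_{i'}g_i^{-1})\big).
\]
\end{lem}

\begin{proof}
Let $\mathcal V$ be the $\s$-algebra generated by $\e$, $a$ and $v_n$. It is globally invariant under $G$.

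\smallskip\noindent\emph{Step 1.} Let $f$ be a bounded function of $w_{n-1}$, let $0\le p<L_n$, and put $F(z)=f(z[p]_n)$. Then $F$ is a $\Sigma_n$-invariant function of $(w_n,\e_n)$. We claim that
\begin{equation}\label{const}
\Ex[F\mid\mathcal V]=\int f\,d\mu.
\end{equation}
The left side is $\Sigma_n$-invariant. The group $\Sigma_n$ fixes $v_n$ and acts transitively on the values of $(\e_l,a_l)_{l<n}$. So the left side equals $\Ex[F\mid v_n]$. By \eqref{indep}, and because $F=f$ on $\{p_n=p\}$,
\[
\Ex[F\mid v_n]=\Ex[F\mid p_n=p,\,v_n]=\Ex[f\mid p_n=p,\,v_n].
\]
The rotation $r_{n-1}$ is uniformly distributed and depends only on $y_{n-1,0}$. This coordinate does not occur in $w_{n-1}$, $v_n$ or $q_{n-1}$. Hence $p_n\equiv q_{n-1}+r_{n-1}$ is independent of the pair $(w_{n-1},v_n)$. Moreover, $w_{n-1}$ and $v_n$ are independent of each other. This proves \eqref{const}.

\smallskip\noindent\emph{Step 2.} Write $g_i=(k_i,\la_i)$. By Lemma \ref{meas}, we can partition $X$ into countably many sets $P\in\mathcal U_n$ on which all the functions $\tau_i=(\s_{g_i})_{\ge n}$ and $p^{(i)}=p_n(g_i*\cdot)$ are constant. Fix such a set $P$. On $P$, the product $\prod_if_i(g_i*x)$ coincides with
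\[
h(x)=\prod_iF_i(\tau_i\la_ix),\qquad\text{where }F_i(z)=f_i(z[p^{(i)}]_n).
\]
Regard $h$ as a function on all of $X$. It is $\Sigma_n$-invariant.

Let $J_i$ be the $C$-component of $\tau_i$, and suppose that the $J_i$ are pairwise distinct. The $i$-th factor of $h$ depends only on $\e$, $a$ and the coordinates $y_{l,\,j+J_i}$ with $l<n$ and $j\in C_{>l}\cap\Sigma_n$. These families of coordinates are disjoint for different $i$, and they do not occur in $v_n$. So the factors are conditionally independent given $\mathcal V$. By \eqref{const} and the invariance of $\mathcal V$, we get $\Ex[h\mid\mathcal V]=\prod_i\int f_i$. Since $h$ is $\Sigma_n$-invariant, \eqref{indep} gives
\[
\Ex[h\mid\mathcal U_n]=\Ex[h\mid v_n]=\prod_i\int f_i\,d\mu .
\]
Therefore $\int_P\prod_if_i(g_i*x)\,d\mu=\mu(P)\prod_i\int f_i$.

\smallskip\noindent\emph{Step 3.} The remaining sets $P$ contribute an error of at most twice their total measure. As $\Sigma$ is central in $G$, we have
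\[
j_{g_{i'}}(x)-j_{g_i}(x)=j_{g_{i'}g_i^{-1}}(g_i*x).
\]
So $J_i=J_{i'}$ holds exactly when $g_i*x\in\Xi_n(g_{i'}g_i^{-1})$, and the estimate follows.
\end{proof}

\begin{thm}\label{mixing}
The action $*$ of $\Z\times\La$ on $X$ is mixing of all orders.
\end{thm}

\begin{proof}
For functions of $w_{n-1}$, combine Lemmas \ref{sep} and \ref{decouple}. An arbitrary $f_i\in L^\infty(X)$ is the $L^1$-limit of its conditional expectations on $w_{n-1}$, which are bounded by $\|f_i\|_\infty$. The error made by this replacement is small uniformly in $g_1,\dots,g_s$.
\end{proof}

\section{Proofs of the Main Results}

By Proposition \ref{newaction}, we may identify
\[
M=L^\infty(X)\rtimes(\Z\times\La)=L^\infty(X)\rtimes G .
\]
This is a $\rm II_1$ factor by Theorem \ref{mixing}. We work with the second description, and denote by $u_\g$, $\g\in G$, its canonical unitaries.

Let $X'=\bar C\times Y$. Let $s_n\in L^\infty(\bar E)$ be the function $(-1)^{\e_n}$, and let $u_n$ be the unitary of the $n$-th generator of $E$. The symmetries $s_n,u_n$ anticommute and generate a copy of $M_2(\mathbb C)$. These copies commute for different $n$ and generate the hyperfinite factor $R=L^\infty(\bar E)\rtimes E$. Thus
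\[
M=B\rtimes(C\times\La),\qquad B=R\,\bar\otimes\,L^\infty(X').
\]
Here $C$ acts trivially on $R$, while for $\la\in\La$,
\begin{equation}\label{rel}
u_\la u_nu_\la^*=u_n,\qquad u_\la s_nu_\la^*=(-1)^{\chi(\la)}s_n .
\end{equation}
For $I\subset\mathbb N$, let $A_I$ be the von Neumann algebra generated by $L^\infty(X')$, the $u_n$ with $n\in I$, and the $s_n$ with $n\notin I$. Note that $A_\emptyset=L^\infty(X)$.

\begin{prop}\label{many}
Each $A_I$ is a Cartan subalgebra of $M$. If the symmetric difference of $I$ and $J$ is infinite, then $A_I$ and $A_J$ are not unitarily conjugate.
\end{prop}

\begin{proof}
Since $C\times\La$ acts freely on $X'$, we have $L^\infty(X')'\cap M=B$. The algebra $A_I$ is the tensor product of $L^\infty(X')$ with a diagonal subalgebra of $R=\bar\bigotimes_nM_2(\mathbb C)$. So it is maximal abelian in $B$, and hence in $M$. It is normalized by all the $s_n$ and $u_n$, by the unitaries of $L^\infty(X')$, and, in view of \eqref{rel}, by $C\times\La$. These elements generate $M$.

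Assume that $I\setminus J$ is infinite. Let $M_k$ be the $*$-algebra generated by $L^\infty(X')$, the unitaries of $C\times\La$, and the $s_i,u_i$ with $i<k$. Take $x,y\in M_k$ and $n\in I\setminus J$ with $n\ge k$. Then $u_n$ commutes with $M_k$, so $E_B(xu_ny)=E_B(xy)u_n$. This element anticommutes with the unitary $s_n\in A_J$, and therefore $E_{A_J}(xu_ny)=0$. The union of the $M_k$ is $\|\cdot\|_2$-dense in $M$, and $u_n\in A_I$. By Kaplansky's density theorem, Lemma \ref{intertwine} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Choose a proper cocycle $b$ and take $\chi=0$. The action $*$ is free and mixing of all orders by Proposition \ref{newaction} and Theorem \ref{mixing}. Its orbit equivalence relation is that of \eqref{model}, which for $\chi=0$ is the product of $E\ca\bar E$ and $C\times\La\ca X'$. The first of these actions generates $\mathcal R_0$, and $\mathcal R_0\cong\mathcal R_0\times\mathcal R_0$. So the relation is stable and $M$ is McDuff. The last assertion follows from Proposition \ref{many}, because there are $2^{\aleph_0}$ subsets of $\mathbb N$ modulo finite sets.
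\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
One implication is contained in Theorem \ref{thmC}. Conversely, a stable relation has an asymptotically invariant sequence of sets of measure $1/2$, coming from the factor $\mathcal R_0$. If the relation is generated by a mixing action, then the Koopman representation on $L^2(X)\ominus\mathbb C$ has almost invariant vectors, and its coefficients vanish at infinity. Hence $\Z\times\La$ has the Haagerup property, and so does $\La$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Choose a proper cocycle $b$ with weakly-$\ell^2$ coefficients and a non-trivial homomorphism $\chi:\La\to\Z/2\Z$. Put $\sgn=(-1)^\chi$. Part (1) is Theorem \ref{mixing}. For part (2), consider the Cartan subalgebra
\[
A=A_{\mathbb N}=LE\,\bar\otimes\,L^\infty(X'),
\]
and suppose that its $2$-cocycle is trivial.

The unitaries $s_n$ and $u_\la$ normalize $A$. By \eqref{rel} they commute up to a sign, so they induce commuting automorphisms of $A$. Lemma \ref{lifts} provides unitaries $f_n,h_\la\in A$ such that
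\[
(f_ns_n)(h_\la u_\la)=(h_\la u_\la)(f_ns_n)\qquad\text{for all }n\ge0,\ \la\in\La.
\]
The left side equals $f_n(s_nh_\la s_n)\,s_nu_\la$. The right side equals $\sgn(\la)\,h_\la(u_\la f_nu_\la^*)\,s_nu_\la$. Since $A$ is abelian, we obtain
\begin{equation}\label{eigen}
u_\la f_nu_\la^*=\sgn(\la)\,f_n\,h_\la^*\,(s_nh_\la s_n).
\end{equation}

For fixed $\la$, the element $h_\la$ is a $\|\cdot\|_2$-limit of elements that involve only $L^\infty(X')$ and finitely many $u_i$. Each of these commutes with $s_n$ for large $n$. Therefore $\|s_nh_\la s_n-h_\la\|_2\to0$, and \eqref{eigen} yields
\[
\|u_\la f_nu_\la^*-\sgn(\la)f_n\|_2\to0\qquad\text{for all }\la\in\La.
\]
So the representation of $\La$ on $L^2(A)=\ell^2(E)\otimes L^2(\bar C)\otimes L^2(Y)$ weakly contains $\sgn$. The group $\La$ acts trivially on the first two tensor factors, so this representation is a multiple of $L^2(Y)$. This contradicts Lemma \ref{gap}.

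Thus the $2$-cocycle of $A$ is non-trivial. That of $L^\infty(X)$ is trivial, so no automorphism of $M$ maps one subalgebra onto the other.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
The group $\mathbb F_n$ is non-amenable and maps onto $\Z/2\Z$. Let $b(\la)$ be the signed indicator function of the geodesic from the identity to $\la$ in the Cayley tree. This is a cocycle with values in $\ell^2(\mathbb F_n)^{\oplus n}$, and $\|b(\la)\|^2$ is the word length of $\la$. Hence Theorem \ref{thmA} applies.
\end{proof}

\begin{rem}
Two refinements of Popa's question are not settled by these examples. First, our actions are not strongly ergodic, since the functions $s_ns_{n+1}$ are asymptotically invariant. We do not know whether a strongly ergodic mixing action can have a second Cartan subalgebra. Second, the subalgebra $A$ in Theorem \ref{thmA} is not of group measure space type. We do not know whether two free mixing actions can have isomorphic crossed products without being orbit equivalent.
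\end{rem}

\end{document}
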